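\documentclass[a4paper,10pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sG}{\mathsf G}
\newcommand{\caQ}{\mathcal Q}
\newcommand{\caK}{\mathcal K}
\newcommand{\caL}{\mathcal L}
\newcommand{\caN}{\mathcal N}
\newcommand{\caO}{\mathcal O}
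\newcommand{\bv}{\mathbf v}
\newcommand{\bu}{\mathbf u}
\newcommand{\Sine}{\mathrm{Sine}_1}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\begin{center}
\large\bf Local eigenvalue statistics of sample covariance matrices\\ with arbitrary population
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $X$ be an $M\times N$ matrix with independent real entries, let $\Sigma$ be a positive diagonal matrix, and set $\caQ=(\Sigma^{1/2}X)(\Sigma^{1/2}X)^*$. We impose no regularity on the spectrum of $\Sigma$. We prove that the deformed Marchenko--Pastur law holds with the optimal error $C/(N\im z)$ at every point $z$ of the upper half plane, where $C$ does not depend on $M$, $N$ or $\Sigma$. We then attach to each energy $E$ an explicit number $\fn(E)$. Away from the bottom of the spectrum, and under polynomial bounds on $M$ and $\Sigma$, the eigenvalues near $E$ converge to the bulk process of the Gaussian orthogonal ensemble if and only if $\fn(E)\to\infty$. In that case the eigenvectors are delocalized and individually obey the Ledoit--P\'ech\'e formula. For supercritical populations whose density vanishes like $(1-t)^b$, $b>1$, Wigner--Dyson statistics begin exactly at distance $N^{-1/(2b)}$ from the edge. For power-law populations they begin exactly at rank $\sqrt N$.
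\end{abstract}

\noindent\textit{AMS Subject Classification (2020)}: 60B20, 62H25, 15B52

\section{Introduction}

Principal component analysis replaces the eigenvalues of a population covariance matrix $\Sigma$ by those of a sample covariance matrix. In high dimension these can behave in two very different ways. A sample eigenvalue may follow one population eigenvalue. It may also mix with so many others that only the universal statistics of the Gaussian orthogonal ensemble (GOE) remain. In this paper we determine where the second behavior occurs for
\begin{equation}
\caQ=(\Sigma^{1/2}X)(\Sigma^{1/2}X)^*,
\end{equation}
where $X$ is $M\times N$ with independent centered entries of variance $1/N$.

The global distribution of the eigenvalues is the deformed Marchenko--Pastur law \cite{MP}. The local theory for $\Sigma\ne I$ has mostly been developed at regular points of this law, that is, where its density is bounded below or has a stable square-root edge \cite{EK,LS2,KY}. Kwak, Lee and Park \cite{KLP} showed that the picture changes without regularity. If the population density vanishes like $(1-t)^b$ with $b>1$, and $N/M$ exceeds a threshold $d_+$, then any fixed number of largest eigenvalues of $\caQ$ follow the order statistics of $\Sigma$. One expects random matrix statistics deeper in the same spectrum, so there should be a transition. Lee and Schnelli \cite{LS1} pointed out the corresponding problem for deformed Wigner matrices. The question is not tied to this family of densities: given any $\Sigma$, at which energies are the local statistics those of the GOE?

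\medskip\noindent\textbf{Main contribution}

Let $m$ be the Stieltjes transform of the deformed Marchenko--Pastur law built from $\Sigma$. The answer depends on the single number
\[
\fn=N(\im m)^2/|m'|,
\]
evaluated one eigenvalue spacing above the real axis. We prove the following.
\begin{itemize}
\item The local law holds with error $C/(N\im z)$ for every $\Sigma$, $M$, $N$ and $z$, with no logarithmic loss (Theorem~\ref{thm:law}).
\item The local statistics at a fixed energy are those of the GOE bulk if and only if $\fn\to\infty$. The divergence may be arbitrarily slow (Theorem~\ref{thm:main}).
\item When $\fn\to\infty$, each nearby eigenvector is delocalized and has a deterministic mass profile (Theorem~\ref{thm:vec}).
\end{itemize}
Corollary~\ref{cor:ex} locates the transition for the model of \cite{KLP} and for power-law spectra. As in \cite{KLP}, $\Sigma$ is diagonal unless $X$ is Gaussian. Our proof of sufficiency leaves out the lowest $o(N)$ eigenvalues of $X^*\Sigma X$; see Assumption~\ref{ass}. For bounded $\fn$ we prove that the GOE limit fails, but we do not identify the limit.

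\medskip\noindent\textbf{Main idea of the proof}

For arbitrary $\Sigma$ the self-consistent equation has no uniform stability bound, and we do not use one. We add the rows of $X$ one at a time and move the spectral parameter so that the deterministic Stieltjes transform stays constant. The normalized error then obeys a linear recursion in which \emph{the variance of the noise is controlled by the damping at every step}. This is why no logarithm accumulates.

Next, integration by parts gives one identity for each row. We find complex weights for which the weighted sum of these identities is the loop equation of the GOE bulk multiplied by a factor of size $\fn$, up to a sum of eigenvector overlaps. A theorem of Bourgade and Huang \cite{BH} turns the loop equations into convergence.

To bound the overlaps, we regard two population eigenvalues as angles that rotate a $2\times2$ Nevanlinna function. The covariance of two rows vanishes when either angle is zero, and its mixed derivative is explicit. One term of this derivative is not small. It is holomorphic, however, and cancels when averaged along two perpendicular rays.

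For the converse, we show that bounded $\fn$ forces the eigenvalues either to have the wrong density or to be more rigid than those of the GOE.

\medskip\noindent\textbf{Related works}

The closest local laws are those of Knowles and Yin \cite{KY} and their extensions to dependent coordinates \cite{FMPW}. They assume a bounded $\Sigma$ and a regular part of the spectrum, and they lose a factor $N^\epsilon$. Regularity is also assumed in recent work on edge universality \cite{CL}. Bounds without loss are known for Wigner matrices \cite{CMS} and $\beta$-ensembles \cite{BMP}. Bulk universality for $\Sigma=I$ is proved in \cite{ESYY,PY}. The oracle formula of Ledoit and P\'ech\'e \cite{LP} was studied for individual eigenvectors, under regularity assumptions, in \cite{LinPan}.

The additive analogue of our problem is the Rosenzweig--Porter model \cite{vSW,Ben,CEH}. There, GOE statistics follow from \cite{LSY} at a polynomial distance from the threshold. That one dimensionless conductance should govern such a transition is an idea of Thouless \cite{Th}.

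Several tools have precedents. Characteristics were used for local laws in \cite{HL,vSW}. Cheng and Montanari \cite{CM} obtained dimension-free estimates at negative $z$ by adding samples along a martingale. Bounding overlaps by a product of two resolvents goes back to \cite{CES}. The derivation of bulk loop equations from a weak form of quantum unique ergodicity appears in \cite{GHW}.

\medskip\noindent\textbf{Organization of the paper}

Section~\ref{sec:res} contains the statements and Section~\ref{sec:pre} the tools. Section~\ref{sec:proof} derives the theorems from two propositions, which are proved in Sections~\ref{sec:flow} and~\ref{sec:fa}. The two examples are worked out in Appendix~\ref{app}.

\section{Definition and Results}\label{sec:res}

\subsection{Definition of the model}

\begin{definition}
Let $M\ge1$ and $N\ge2$. Let $X=(x_{\alpha a})$ be an $M\times N$ matrix with independent real entries such that
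\begin{equation}
\E x_{\alpha a}=0,\qquad \E x_{\alpha a}^2=N^{-1},\qquad \E|x_{\alpha a}|^q\le c_qN^{-q/2}\quad(q\ge3).
\end{equation}
Let $\Sigma=\operatorname{diag}(\sigma_1,\dots,\sigma_M)$ be deterministic with $\sigma_\alpha>0$. We write $\lambda_1\ge\dots\ge\lambda_N$ for the eigenvalues of $Q=X^*\Sigma X$ and $\bu_i$ for real orthonormal eigenvectors. If $\lambda_i>0$, then $\bv_i=\lambda_i^{-1/2}\Sigma^{1/2}X\bu_i$ is a unit eigenvector of $\caQ$ with eigenvalue $\lambda_i$.
\end{definition}

Set $G(z)=(Q-z)^{-1}$ and $m_Q=N^{-1}\Tr G$. For $z\in\C^+$ the equation
\begin{equation}\label{mp}
z=-\frac1m+\frac1N\sum_\alpha\frac{\sigma_\alpha}{1+\sigma_\alpha m}
\end{equation}
has a unique solution $m=m(z)\in\C^+$. It is the Stieltjes transform of a probability measure $\mu$ on $[0,\infty)$ without atoms in $(0,\infty)$ \cite{MP,SC}. In \cite{KLP} it is called $\widehat m_{fc}$.

\subsection{The conductance and the assumptions on $\Sigma$}

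For $E>0$, the function $\eta\mapsto N\eta\im m(E+\ii\eta)$ increases from $0$ to $N$.

\begin{definition}
The \emph{spacing} $\Delta$ and the \emph{conductance} $\fn$ at $E>0$ are defined by
\begin{equation}
N\Delta\im m(E+\ii\Delta)=1,\qquad \fn=\frac{N(\im m(E+\ii\Delta))^2}{|m'(E+\ii\Delta)|}.
\end{equation}
We write $z_*=E+\ii\Delta$, $m_*=m(z_*)$ and $\Gamma=\im m_*$.
\end{definition}

Since $|m'|\le\im m/\im z$, we have $\fn\ge1$. One may think of $\fn$ as the number of eigenvalues in the window around $E$ on which $m$ is nearly constant.

\begin{assumption}\label{ass}
There is a constant $\fc>0$ such that $M\le N^{1/\fc}$, $\|\Sigma\|\le N^{1/\fc}E$ and $\mu([0,E])\ge\fc$.
\end{assumption}

The last condition says that $E$ lies among the top $(1-\fc)N$ eigenvalues. It holds for every $E>0$ if $M\le(1-\fc)N$.

\subsection{Main results}

The first result does not use Assumption~\ref{ass}. We write $\|Y\|_q=(\E|Y|^q)^{1/q}$.

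\begin{theorem}[Local law]\label{thm:law}
For each $q\ge1$ there is a constant $C$, depending only on $q$ and the moment bounds $c_3,c_4,\dots$, with the following property. For all $M$, $N$, $\Sigma$, all $z=E+\ii\eta\in\C^+$ and every deterministic unit vector $\bv\in\R^N$,
\begin{equation}
\|m_Q(z)-m(z)\|_q\le\frac C{N\eta},\qquad
\|\bv^TG(z)\bv-m(z)\|_q\le C\sqrt{\frac{\im m(z)}{N\eta}}+\frac C{N\eta}.
\end{equation}
Moreover, for every $E>0$,
\begin{equation}\label{count}
\big\|\#\{i:\lambda_i\le E\}-N\mu([0,E])\big\|_q\le C\log(M+N).
\end{equation}
\end{theorem}

In the remaining statements $N\to\infty$. The quantities $M$, $\Sigma$, $E$ and the law of $X$ may depend on $N$, while the constants $c_q$ and $\fc$ are fixed. We denote by $\Sine$ the bulk limit of the GOE, normalized to have intensity $1/\pi$. Point processes carry the vague topology.

\begin{theorem}[Criterion for GOE statistics]\label{thm:main}
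Under Assumption~\ref{ass}, the point process $\sum_i\delta_{(\lambda_i-E)/\Delta}$ converges in distribution to $\Sine$ if and only if $\fn\to\infty$. The ``only if'' part holds without Assumption~\ref{ass}.
\end{theorem}

Let $(\pi_\alpha)$ be the probability vector proportional to $\sigma_\alpha/|1+\sigma_\alpha m_*|^2$.

\begin{theorem}[Eigenvectors]\label{thm:vec}
Suppose that Assumption~\ref{ass} holds and $\fn\to\infty$. Fix $K>0$ and let $I=\{i:|\lambda_i-E|\le K\Delta\}$. Then, for all deterministic numbers $|\phi_\alpha|\le1$,
\begin{gather}
\E\sum_{i\in I}\sum_\alpha\bv_i(\alpha)^4\le\frac C\fn,\label{v1}\\
\E\sum_{i,j\in I}\Big|\sum_\alpha\phi_\alpha\bv_i(\alpha)\bv_j(\alpha)-\delta_{ij}\sum_\alpha\phi_\alpha\pi_\alpha\Big|^2\le\frac C{\log\fn},\label{v2}\\
\E\sum_{i\in I}\big|E|m_*|^2\,\bv_i^T\Sigma\bv_i-1\big|^2\le\frac C{\log\fn}.\label{v3}
\end{gather}
\end{theorem}

Estimate \eqref{v3} is the Ledoit--P\'ech\'e formula $\bv_i^T\Sigma\bv_i\approx1/(\lambda_i|m(\lambda_i)|^2)$ for single eigenvectors, with a relative error.

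\begin{corollary}\label{cor:ex}
\emph{(i)} Let $N/M=d$ be fixed. Let the $\sigma_\alpha$ be independent of $X$ and i.i.d.\ with law $\nu(\dd t)=(1-t)^bh(t)\,\dd t$ on $[l,1]$, where $l>0$, $b>1$, and $h\in C^1[l,1]$ is positive. Suppose that
\[
d>d_+:=\int\frac{t^2\,\nu(\dd t)}{(1-t)^2},\qquad\text{and set}\quad L_+=1+\frac1d\int\frac{t\,\nu(\dd t)}{1-t}.
\]
Let $E=L_+-\kappa$ with $0\le\kappa\to0$. The conditional law of $\sum_i\delta_{(\lambda_i-E)/\Delta}$ given $\Sigma$ converges in probability to the law of $\Sine$ if and only if $N\kappa^{2b}\to\infty$.

\emph{(ii)} Let $\sigma_\alpha=\alpha^{-a}$ with $a>1$ fixed. Let $E=\sigma_k$, where $k=o(N)$ and $2k\le M\le N^C$. Then $\sum_i\delta_{(\lambda_i-E)/\Delta}$ converges to $\Sine$ if and only if $k/\sqrt N\to\infty$.
\end{corollary}

Part (i) concerns the supercritical model of \cite{KLP}. Under its limiting law, the energy $L_+-N^{-1/(2b)}$ corresponds to a rank of order $N^{(b-1)/(2b)}$.

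\begin{remark}
If $X$ is Gaussian, rotation invariance extends all statements to non-diagonal $\Sigma$. The coordinates $\bv_i(\alpha)$ are then taken in an eigenbasis of $\Sigma$.
\end{remark}

\section{Preliminaries}\label{sec:pre}

\subsection{Notations}

We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$. The notation $Y=\caO(x)$ means $\|Y\|_q\le C_qx$ for every $q$. Constants never depend on $M$, $N$, $\Sigma$ or $E$. By Cauchy's formula, such bounds on a holomorphic function pass to its derivatives and to its supremum over a smaller set. We denote by $\xi_\alpha\in\R^N$ the $\alpha$-th row of $\sqrt NX$.

If $\varphi$ is the Stieltjes transform of a positive measure, then $\eta\im\varphi(E+\ii\eta)$ is nondecreasing in $\eta$, and $\eta^{-1}\im\varphi(E+\ii\eta)$ is nonincreasing. Integrating $|\varphi'|\le\im\varphi/\eta$ gives
\begin{equation}\label{mono}
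|\varphi(E+\ii\eta)-\varphi(E+\ii\eta')|\le\frac{\eta'}\eta\im\varphi(E+\ii\eta'),\qquad\eta\le\eta'.
\end{equation}

\subsection{Deformed Marchenko--Pastur law}

The imaginary part of \eqref{mp}, followed by the Cauchy--Schwarz inequality in \eqref{mp}, gives
\begin{equation}\label{ward}
\frac1N\sum_\alpha\Big|\frac{\sigma_\alpha m}{1+\sigma_\alpha m}\Big|^2=1-\frac{\eta|m|^2}{\im m}<1,\qquad |zm|\le1+\sqrt{M/N}.
\end{equation}
Fix $E>0$. We use the local variable $\zeta=(z-E)/\Delta$ and put
\begin{equation}
p_0=\frac{\re m_*}\Gamma,\qquad t_\alpha=\Gamma\sigma_\alpha,\qquad p_\alpha=p_0+\frac1{t_\alpha},\qquad \hat s(\zeta)=\frac{m(z)}\Gamma-p_0.
\end{equation}
Then $\hat s(\ii)=\ii$ and $|\hat s'(\ii)|=1/\fn$. Equation \eqref{mp} becomes $f(\hat s(\zeta))=\zeta$, where
\begin{equation}
f(s)=-\frac E\Delta-\frac N{p_0+s}+\sum_\alpha\frac1{p_\alpha+s}.
\end{equation}
For $0\le\alpha\le M$ let $e_\alpha=1/(p_\alpha+\ii)$. Sums over $\alpha$ never include $0$. These numbers satisfy
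\begin{equation}\label{circle}
|e_\alpha|\le1,\qquad\im e_\alpha=-|e_\alpha|^2,\qquad\varepsilon_\alpha:=e_\alpha/\bar e_\alpha=1-2\ii e_\alpha.
\end{equation}
Let $g=N|e_0|^2\le N$. Since $\im f(\ii)=1$, we have $\sum_\alpha|e_\alpha|^2=g-1$. The weights mentioned in the introduction are
\begin{equation}\label{weights}
w_\alpha=|e_\alpha|^2(\varepsilon_0-\varepsilon_\alpha)=2\ii|e_\alpha|^2(e_\alpha-e_0)=-2\ii e_0d_\alpha e_\alpha,\qquad d_\alpha:=\frac{|e_\alpha|^2}{t_\alpha}.
\end{equation}

\begin{lemma}\label{lem:w}
We have $\fn\le2g$ and $\big||\sum w_\alpha|-\fn\big|\le1$. Moreover,
\begin{equation}
\sum|w_\alpha||e_\alpha|\le2\fn,\qquad\sum|w_\alpha|^2\le\sum\frac{|w_\alpha|^2}{|e_\alpha|^2}\le4\fn,\qquad\sum|w_\alpha|\le2\sqrt{g\fn}.
\end{equation}
\end{lemma}
\begin{proof}
The number $f'(\ii)=Ne_0^2-\sum e_\alpha^2=\varepsilon_0+\sum w_\alpha$ has modulus $\fn$. This gives the first two claims. Next,
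\[
\sum|w_\alpha||e_\alpha|=-2|e_0|\im\sum d_\alpha e_\alpha\le\Big|\sum w_\alpha\Big|,\qquad
\sum\frac{|w_\alpha|^2}{|e_\alpha|^2}=2\re\Big(\bar\varepsilon_0\sum w_\alpha\Big).
\]
The last claim follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:f}
On each compact subset of $\C^+$ we have $|f|\lesssim\fn$. There is an absolute constant $c>0$ such that $|\hat s(\zeta)-\ii|\lesssim|\zeta-\ii|/\fn$ for all $\zeta\in\C^+$ with $|\zeta-\ii|\le c\fn$.
\end{lemma}
\begin{proof}
Let $t=s-\ii$ and $k(e)=(1-2\ii e)/(1+te)$. Then
\[
f(s)-\ii=t\Big(k(e_0)-\sum|e_\alpha|^2\big(k(e_\alpha)-k(e_0)\big)\Big).
\]
On a compact set, $|1+te_\alpha|=|p_\alpha+s|/|p_\alpha+\ii|$ is bounded below. Hence $k(e_\alpha)-k(e_0)=k'(e_0)(e_\alpha-e_0)+O(|e_\alpha-e_0|^2)$, and Lemma~\ref{lem:w} gives the first claim.

The function $f/\fn$ is thus bounded near $\ii$, and its derivative at $\ii$ has modulus one. So $f$ has a local inverse on $|\zeta-\ii|\le c\fn$ with derivative $O(1/\fn)$. This inverse agrees with $\hat s$ near $\ii$, and therefore on the part of the disc that lies in $\C^+$.
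\end{proof}

The next lemma is the only place where $\mu([0,E])\ge\fc$ is used.

\begin{lemma}\label{lem:growth}
Under Assumption~\ref{ass}, $y\im\hat s(\ii y)\gtrsim y^{1/5}$ for $1\le y\le N$.
\end{lemma}
\begin{proof}
We first show that $\fn\gtrsim N|e_0|^4$. Suppose that $\fn/(N|e_0|^4)\to0$ along a sequence of models. Then $g\to\infty$. Put $r_\alpha=e_\alpha/e_0=\sigma_\alpha m_*/(1+\sigma_\alpha m_*)$. By Lemma~\ref{lem:w},
\begin{equation}\label{rconc}
\frac1N\sum|r_\alpha|^2=1-\frac1g\to1,\qquad\frac1N\sum|r_\alpha|^2|1-r_\alpha|^2\to0.
\end{equation}
We have
\[
\int\log(z_*-x)\,\mu(\dd x)=\log\Big(-\frac1{m_*}\Big)+\frac1N\sum\big(\log(1+\sigma_\alpha m_*)-r_\alpha\big).
\]
Indeed, as functions of $z_*$ both sides have derivative $-m$ by \eqref{mp}, and their difference vanishes at infinity. Since $1+\sigma_\alpha m_*=1/(1-r_\alpha)\in\C^+$, each summand has imaginary part at least $-C|r_\alpha|^2$. If $|1-r_\alpha|\le1/2$, its imaginary part is $\arg m_*+O(|1-r_\alpha|)$. By \eqref{rconc}, the right side therefore has imaginary part at least $\pi-o(1)$. The left side has imaginary part at most $\pi-\fc\pi/2$, a contradiction.

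Now let $\ell=y\im\hat s(\ii y)\ge1$ and $t=\hat s(\ii y)-\ii$. By \eqref{mono}, $|t|\le\ell$. If $|te_0|>1/2$, then $y\le N\lesssim\fn\ell^4$. Suppose that $|te_0|\le1/2$, and put $\rho_\alpha=|1+te_\alpha|^2$. The equation $\im f(\hat s(\ii y))=y$ and the convexity of $1/\rho$ give
\[
\frac{y^2}\ell=\frac g{\rho_0}-\sum\frac{|e_\alpha|^2}{\rho_\alpha}\le\frac1{\rho_0}+\frac1{\rho_0^2}\sum|e_\alpha|^2(\rho_\alpha-\rho_0).
\]
By \eqref{circle}, $\rho_\alpha=1+2\re(te_\alpha)-|t|^2\im e_\alpha$ is real affine in $e_\alpha$. So the last sum is $O(\ell^2|\sum w_\alpha|)$, and $y^2\lesssim\fn\ell^3$. In both cases $y\lesssim\fn\ell^4$. Finally, $\ell\gtrsim\min(y,\fn)$ by Lemma~\ref{lem:f} and monotonicity. Hence $y\lesssim\ell^5$.
\end{proof}

\subsection{Minors and resolvent identities}

For $\zeta\in\C\setminus\R$ put
\[
\sG(\zeta)=\Delta G(E+\Delta\zeta),\qquad s(\zeta)=\Tr\sG(\zeta)-p_0=\frac{m_Q(z)}\Gamma-p_0.
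\]
Note that $Q/\Delta=\sum t_\alpha\xi_\alpha\xi_\alpha^T$. Given a set $\mathbb T$ of one or two row indices, let $\sG^\circ$ and $s^\circ$ be the same objects with these rows removed, and let
\begin{equation}
S^\circ(\zeta)=\big(\xi_\alpha^T\sG^\circ(\zeta)\xi_\beta-p_0\delta_{\alpha\beta}\big)_{\alpha,\beta\in\mathbb T}.
\end{equation}
Define $\theta_\alpha\in(-\pi/2,\pi/2]$ by $\cot\theta_\alpha=p_\alpha$, so that $|\sin\theta_\alpha|=|e_\alpha|$. Put $\chi_\alpha=t_\alpha\xi_\alpha/\sin\theta_\alpha$. For $\mathbb T=\{\alpha\}$, the Sherman--Morrison formula gives
\begin{gather}
s=s^\circ-\frac{(S^\circ)'}{p_\alpha+S^\circ},\label{sm1}\\
s_\alpha:=p_\alpha-\frac{1+p_\alpha^2}{p_\alpha+S^\circ}=S^\circ-\frac{1+(S^\circ)^2}{p_\alpha+S^\circ}=\chi_\alpha^T\sG\chi_\alpha-p_0-t_\alpha(1+p_0^2).\label{sm2}
\end{gather}

\begin{lemma}\label{lem:sum}
We have $\sum d_\alpha=E/\Delta+p_0$ and
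\begin{equation}
\sum w_\alpha(p_\alpha+\ii)(s_\alpha-s)=-2\ii e_0\big(p_0(\zeta-s)+\zeta s+1\big).
\end{equation}
\end{lemma}
\begin{proof}
Equation \eqref{mp} reads $\sum(1-e_\alpha/t_\alpha)=N+Nz_*m_*$. Its imaginary part is the first claim. The identity $\Tr GQ=N+Nzm_Q$ reads $\sum\big(1-[t_\alpha(p_\alpha+S^\circ)]^{-1}\big)=N+Nzm_Q$. Subtracting gives
\[
\sum d_\alpha(s_\alpha-\ii)=(E/\Delta+\zeta)(p_0+s)-(E/\Delta+\ii)(p_0+\ii).
\]
Now subtract $(s-\ii)\sum d_\alpha$ and use $w_\alpha(p_\alpha+\ii)=-2\ii e_0d_\alpha$.
\end{proof}

\subsection{Concentration estimates}

For a deterministic matrix $A$, a deterministic vector $\mathbf a$ and $\alpha\ne\beta$, we have
\begin{equation}\label{conc}
\mathbf a^T\xi_\alpha=\caO(|\mathbf a|),\qquad\xi_\alpha^TA\xi_\alpha-\Tr A=\caO(\|A\|_\HS),\qquad\xi_\alpha^TA\xi_\beta=\caO(\|A\|_\HS);
\end{equation}
see \cite[Lemma B.26]{BS}. We also need a martingale inequality with random damping.

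\begin{lemma}\label{lem:mart}
Let $y_0=0$ and $y_k=a_ky_{k-1}+\fm_k+r_k$. Here $a_k\in\C$ is predictable with $|a_k|\le1$, $r_k$ is adapted, and $\fm_k$ is a martingale difference. Let $q\ge2$. Suppose that the conditional $L^q$ norm of $\fm_k$ is at most $\sqrt{\gamma_k}$, where $\gamma_k$ is predictable and $\sum\gamma_k\le\bar\gamma$ for a constant $\bar\gamma$. Then
\[
\big\|\max_k|y_k|\big\|_q\le C_q\sqrt{\bar\gamma}+\Big\|\sum|r_k|\Big\|_q.
\]
\end{lemma}
\begin{proof}
We construct $\hat y_k\in\C\times\R$ with first coordinate $y_k$, starting from $0$. Choose a predictable orthogonal map $O_k$ such that $O_k\hat y_{k-1}$ has first coordinate $a_ky_{k-1}$. This is possible because $|a_k|\le1$. Set $\hat y_k=O_k\hat y_{k-1}+(\fm_k+r_k,0)$. Then $(O_k\cdots O_1)^{-1}\hat y_k$ is a sum of predictable rotations of the vectors $(\fm_j+r_j,0)$. Apply the Burkholder--Davis--Gundy inequality to its martingale part. By H\"older's inequality, $(\sum|\fm_k|^2)^{q/2}\le\bar\gamma^{q/2-1}\sum\gamma_k^{1-q/2}|\fm_k|^q$, and this has expectation at most $\bar\gamma^{q/2}$.
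\end{proof}

\subsection{Two facts about $\Sine$}

Fix $r\ge0$ and $\zeta,\zeta_1,\dots,\zeta_r\in\C\setminus\R$. Let $\Phi=\prod_js(\zeta_j)$ and $\Phi_j=\prod_{k\ne j}s(\zeta_k)$. For holomorphic $\varphi$ put
\begin{equation}
\caL(\varphi)=\Phi\cdot\big(s(\zeta)\varphi(\zeta)+\varphi'(\zeta)\big)+2\sum_{j=1}^r\Phi_j\,\partial_{\zeta_j}\frac{\varphi(\zeta)-\varphi(\zeta_j)}{\zeta-\zeta_j}.
\end{equation}
The following is a special case of \cite[Theorem 1.9]{BH}. A second proof of the underlying characterization is given in \cite{Ria}.

\begin{theorem}[Bourgade--Huang]\label{thm:BH}
For each $N$, let $s(\zeta)$ be a real constant plus $\sum_i(x_i-\zeta)^{-1}$, where $x_1,\dots,x_N$ are random real points. Suppose that $\E[\Phi+\caL(s)]\to0$ for each $r\ge0$, uniformly for $\zeta,\zeta_1,\dots,\zeta_r$ in compact subsets of $\C\setminus\R$. Then $\sum_i\delta_{x_i}$ converges in distribution to $\Sine$.
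\end{theorem}

The form factor of $\Sine$ vanishes linearly at the origin \cite{Mehta}. Hence its points $x_i$ satisfy
\begin{equation}\label{sinevar}
\lim_{y\to\infty}\Var\sum_i\frac{y^2}{x_i^2+y^2}>0.
\end{equation}

\section{Proof of Main Results}\label{sec:proof}

The argument has three parts.
\begin{itemize}
\item Theorem~\ref{thm:law} follows by monotonicity from Proposition~\ref{prop:flow}, which treats large $N\eta\im m$.
\item Sufficiency in Theorem~\ref{thm:main} and Theorem~\ref{thm:vec} rest on the overlap estimate in Proposition~\ref{prop:fa}.
\item Necessity follows from Lemma~\ref{lem:f} and the second part of Proposition~\ref{prop:flow}.
\end{itemize}

\subsection{Proof of Theorem~\ref{thm:law}}

\begin{proposition}\label{prop:flow}
Let $z=E+\ii\eta\in\C^+$ and $\ell=N\eta\im m(z)$.

\emph{(i)} For each $q\ge4$ there are constants $C,\ell_*$ such that, if $\ell\ge\ell_*$, there is an event $\mathcal A$ with $\p(\mathcal A^c)\le C\ell^{-q/10}$ and
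\[
\|\mathbf 1_{\mathcal A}(m_Q-m)\|_q\le\frac{C\im m}\ell,\qquad\|\mathbf 1_{\mathcal A}(\bv^TG\bv-m)\|_q\le\frac{C\im m}{\sqrt\ell}.
\]

\emph{(ii)} If $\ell\to\infty$ and $\eta|m'|/\im m\to1$ along a sequence, then $\Var(N\eta\,m_Q(z))\to0$.
\end{proposition}

The proof is in Section~\ref{sec:flow}.

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Let $x\ge10\ell_*$. We show that each error exceeds $x$ times its claimed order with probability $O(x^{-q/10})$. Since $q$ is arbitrary, this suffices.

If $\ell\ge x/10$, use Proposition~\ref{prop:flow}(i) and Markov's inequality. If $N\le x/10$, both errors are at most $2/\eta\le x/(N\eta)$. In the remaining case choose $z'=E+\ii\eta'$ with $\eta'>\eta$ and $N\eta'\im m(z')=x/10$. Outside an event of probability $O(x^{-q/10})$, both errors at $z'$ are at most $\im m(z')$. By \eqref{mono}, the errors at $z$ are then at most $4\eta'\im m(z')/\eta\le x/(N\eta)$.

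Let $\phi$ be supported in $[-1,1]$ with $\|\phi\|_{C^2}\le1$. The Helffer--Sj\"ostrand formula now gives, for all $x_0\in\R$ and $r>0$,
\[
\sum_i\phi\Big(\frac{\lambda_i-x_0}r\Big)-N\int\phi\Big(\frac{x-x_0}r\Big)\mu(\dd x)=\caO(1).
\]
On $[0,\infty)$, the indicator of $[0,E]$ lies between two sums of $O(1+\log_+(E/\Delta))$ such functions that differ only on $[E-\Delta,E+\Delta]$. This interval has $N\mu$-measure at most $2$. Also $E/\Delta=N\Gamma E\le N+\sqrt{MN}$ by \eqref{ward}. This proves \eqref{count}.
\end{proof}

\subsection{A priori bounds}\label{sec:apriori}

In Sections~\ref{sec:apriori}--\ref{sec:vec} and Section~\ref{sec:fa}, we suppose that Assumption~\ref{ass} holds and that $\fn$ is large. We consider $\zeta$ with
\begin{equation}\label{range}
y:=\im\zeta\gtrsim1+|\zeta|,\qquad y\lesssim\fn^{1/5}.
\end{equation}
This range contains any fixed compact subset of $\C^+$. The lower half plane is covered by conjugation.

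By interlacing, removing one or two rows changes $m_Q$ by $O(1/(N\eta))$. Applying Theorem~\ref{thm:law} to both matrices shows that it also changes $m$ by $O(1/(N\eta))$. So Theorem~\ref{thm:law} holds for the minors with the original $m$. Combining it with Lemma~\ref{lem:f}, \eqref{conc} and the Ward identity $\sG^\circ(\sG^\circ)^*=\im\sG^\circ/y$, we obtain
\begin{equation}\label{apriori}
\begin{gathered}
s^\circ-\ii=\caO(y^{-1}),\qquad S^\circ-\ii=\caO(y^{-1/2}),\\
\sG^\circ_{aa}=\caO\big((Ng)^{-1/2}\big),\qquad(\sG^\circ\xi_\alpha)_a=\caO(N^{-1/2})\quad(\alpha\in\mathbb T).
\end{gathered}
\end{equation}
For the second line we used $N\sG^\circ_{aa}=p_0+\caO(1)$ and $1+p_0^2=N/g$.

\begin{lemma}\label{lem:neg}
Let $\Omega$ be the event $\im S^\circ(\ii)\ge1/(2N^2)$. Then $\p(\Omega^c)\le C_DN^{-D}$ for every $D$, and in the range \eqref{range}
\begin{equation}\label{neg}
\mathbf 1_\Omega\|(\im S^\circ(\zeta))^{-1}\|=\caO(1).
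\end{equation}
For $\mathbb T=\{\alpha\}$ we have $(p_\alpha+S^\circ)^{-1}=\caO(|e_\alpha|)$ and $s_\alpha=\caO(1)$. These bounds and \eqref{apriori} remain true if one entry of $\xi_\alpha$, $\alpha\in\mathbb T$, is multiplied by a number in $[0,1]$.
\end{lemma}
\begin{proof}
Let $1\le x\le N$ and $\ell=x\im\hat s(\ii x)\ge1$. By Theorem~\ref{thm:law} and \eqref{conc}, $S^\circ(\ii x)-\hat s(\ii x)=\caO(\ell^{-1/2}\im\hat s(\ii x))$. By Lemma~\ref{lem:growth}, with probability at least $1-C_Dx^{-D}$,
\[
\im S^\circ(\ii)\ge\frac{\im S^\circ(\ii x)}x\ge\frac1{2x^2}.
\]
This proves the bound on $\p(\Omega^c)$ and \eqref{neg} at $\zeta=\ii$. For general $\zeta$, Harnack's inequality gives $\im S^\circ(\zeta)\gtrsim\im S^\circ(\ii)/y$. By \eqref{apriori} we also have $\im S^\circ(\zeta)\ge1/2$ with probability at least $1-C_Dy^{-D}$. This proves \eqref{neg}.

On $\Omega$ we use $|p_\alpha+\ii|/|p_\alpha+S^\circ|\le1+|S^\circ-\ii|/\im S^\circ$. Off $\Omega$ we use
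\[
\frac{p_\alpha+\ii}{p_\alpha+S^\circ}=-(1+\sigma_\alpha m_*)\,z\,(\caQ-z)^{-1}_{\alpha\alpha}=O(N^C),
\]
which follows from \eqref{ward} and Assumption~\ref{ass}. The bound on $s_\alpha$ now follows from \eqref{sm2}. Rescaling one entry of $\xi_\alpha$ changes the conditional mean of $S^\circ(\zeta)$ by at most $1/\im\zeta$ and preserves the concentration bounds. The argument is therefore unaffected.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}: sufficiency}

\begin{lemma}\label{lem:stein}
For fixed $r$, uniformly in $\alpha$ and in $\zeta,\zeta_1,\dots,\zeta_r$ in a compact subset of $\C\setminus\R$,
\begin{equation}\label{row}
\E\big[\Phi+\caL(s_\alpha)+p_\alpha\Phi\cdot(s_\alpha-s)(\zeta)\big]=O(g^{-1/2}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathbb T=\{\alpha\}$, $\xi=\xi_\alpha$, $p=p_\alpha$ and $\partial_a=\partial/\partial\xi(a)$. Functions without an argument are evaluated at $\zeta$. Put
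\[
H=\Phi\cdot(p-s_\alpha),\qquad F_a=(\sG^\circ\xi)_aH,\qquad\mathcal V=\sum_a(\sG^\circ\xi)_a\partial_a.
\]
Then $\sum_a(\xi(a)F_a-\partial_aF_a)=(S^\circ-s^\circ)H-\mathcal VH$. Also $\mathcal VS^\circ(\zeta')=2(S^\circ(\zeta)-S^\circ(\zeta'))/(\zeta-\zeta')$. From \eqref{sm1} and \eqref{sm2} we get
\begin{gather*}
(S^\circ-s^\circ)(p-s_\alpha)=1+ss_\alpha+p(s_\alpha-s)-s_\alpha',\qquad\mathcal Vs_\alpha=2s_\alpha',\\
(p-s_\alpha)\,\mathcal Vs(\zeta_j)=-2\,\partial_{\zeta_j}\frac{s_\alpha(\zeta)-s_\alpha(\zeta_j)}{\zeta-\zeta_j}.
\end{gather*}
Hence the left side of \eqref{row} equals $\sum_a\E[\xi(a)F_a-\partial_aF_a]$.

For a centered variable $x$ of variance one, Taylor's formula gives
\[
\E[xF(x)-F'(x)]=\int_0^1\E\big[((1-t)x^3-x)F''(tx)\big]\,\dd t.
\]
It remains to bound $\partial_a^2F_a=2\sG^\circ_{aa}\partial_aH+(\sG^\circ\xi)_a\partial_a^2H$ with the entry $\xi(a)$ rescaled. By \eqref{apriori}, $\partial_aS^\circ=\caO(N^{-1/2})$ and $\partial_a^2S^\circ=\caO((Ng)^{-1/2})$. By Lemma~\ref{lem:neg} and $g\le N$, the derivatives of $s_\alpha$ obey the same bounds. Those of $s(\zeta_j)$ obey them with an extra factor $|e_\alpha|$, by \eqref{sm1}. This factor compensates for $p-s_\alpha=\caO(1/|e_\alpha|)$. Thus $\partial_aH=\caO(N^{-1/2})$, $\partial_a^2H=\caO((Ng)^{-1/2})$ and $\partial_a^2F_a=\caO(N^{-1}g^{-1/2})$. Summing over $a$ completes the proof.
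\end{proof}

The next proposition allows us to replace $s_\alpha$ by $s$ on average. It is proved in Section~\ref{sec:fa}.

\begin{proposition}\label{prop:fa}
Let $b_\alpha\in\C$ be deterministic, with $\sum|b_\alpha||e_\alpha|\lesssim1$ and $\sum|b_\alpha|^2\lesssim1/\fn$. Put
\[
B=\sum b_\alpha(\chi_\alpha\chi_\alpha^T-1),\qquad W=\sum b_\alpha(s_\alpha-s).
\]
For $\zeta_0\in\C^+$, with $y=\im\zeta_0$ and $P=y\im\sG(\zeta_0)$, let
\begin{equation}\label{K}
\caK(\zeta_0)=\Tr PBPB^*+|W(\zeta_0)|^2+y^2|W'(\zeta_0)|^2.
\end{equation}
There is a deterministic $\zeta_0=y(\pm1+\ii)$ with $y\ge1$ such that $\E\caK(\zeta_0)\lesssim1/\log\fn$.
\end{proposition}

\begin{proof}[Proof of sufficiency]
Take $b_\alpha=w_\alpha/\sum_\beta w_\beta$. By Lemma~\ref{lem:w}, Proposition~\ref{prop:fa} applies. Write $x_i=(\lambda_i-E)/\Delta$, $B_{ij}=\bu_i^TB\bu_j$ and $P_i=y^2/|x_i-\zeta_0|^2$. Then
\begin{equation}\label{pos}
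\Tr PBPB^*=\sum_{i,j}P_iP_j|B_{ij}|^2.
\end{equation}
By \eqref{sm2}, $W$ is a constant plus $\Tr B\sG$. Hence
\[
W(\zeta)=W(\zeta_0)+(\zeta-\zeta_0)W'(\zeta_0)+\sum_i\frac{(\zeta-\zeta_0)^2B_{ii}}{(x_i-\zeta_0)^2(x_i-\zeta)}.
\]
On a compact subset of $\C\setminus\R$ we have $|\zeta-\zeta_0|\lesssim y$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{Wbound}
|W(\zeta)|^2\lesssim\caK(\zeta_0)\,(1+\im s(\ii)).
\end{equation}

Multiply \eqref{row} by $b_\alpha$ and sum over $\alpha$. By Lemma~\ref{lem:w}, the errors add up to $O(\fn^{-1/2})$. By Lemma~\ref{lem:sum}, $\sum b_\alpha p_\alpha(s_\alpha-s)=-\ii W+\caO(1/\fn)$. Therefore
\[
\E[\Phi+\caL(s)]=\E[\ii\Phi W(\zeta)-\caL(W)]+O(\fn^{-1/2})=O\big((\log\fn)^{-1/2}\big),
\]
where we used \eqref{Wbound} and $s=\caO(1)$. Theorem~\ref{thm:BH} completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vec}}\label{sec:vec}

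Let $\bar d=\sum d_\alpha$, so that $\pi_\alpha=d_\alpha/\bar d$. By \eqref{weights} and Lemma~\ref{lem:w}, $\bar d\gtrsim\fn/|e_0|\gtrsim\fn(1+|p_0|)$. Since $d_\alpha=(p_\alpha-p_0)/(1+p_\alpha^2)\le1+|p_0|$, we get $\max\pi_\alpha\lesssim1/\fn$. By Lemma~\ref{lem:sum}, both $E/\Delta$ and $\lambda_i/\Delta$, $i\in I$, equal $\bar d(1+O(1/\fn))$. For $i,j\in I$ the definitions give
\begin{equation}\label{overlap}
\pi_\alpha(\chi_\alpha^T\bu_i)(\chi_\alpha^T\bu_j)=\frac{\sqrt{\lambda_i\lambda_j}}{\Delta\bar d}\,\bv_i(\alpha)\bv_j(\alpha).
\end{equation}
In particular $\sum_{i\in I}\bv_i(\alpha)^2\lesssim\pi_\alpha\im s_\alpha(\ii)=\caO(\pi_\alpha)$. Squaring and summing over $\alpha$ proves \eqref{v1}.

We have $P_i\gtrsim1$ for $i\in I$, and $|I|=\caO(1)$. So \eqref{v2} follows from \eqref{pos}, \eqref{overlap} and Proposition~\ref{prop:fa} with $b_\alpha=\pi_\alpha\phi_\alpha$. For \eqref{v3} take
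\[
b_\alpha=\frac{\pi_\alpha\sigma_\alpha}{\sum\pi_\beta\sigma_\beta}=\frac{|e_\alpha|^2}{g-1},\qquad\text{where}\quad\sum\pi_\beta\sigma_\beta=\frac{g-1}{\Gamma\bar d}=\frac{1+O(1/\fn)}{E|m_*|^2}.
\]
These weights are admissible because $g\ge\fn/2$.\qed

\subsection{Proof of Theorem~\ref{thm:main}: necessity}

Suppose that the point process converges to $\Sine$ while $\fn$ is bounded along a subsequence. We pass to further subsequences and mark limits by the index $\infty$. Since $\hat s(\ii)=\ii$, we may assume that $\hat s\to\hat s_\infty:\C^+\to\C^+$ locally uniformly. By Lemma~\ref{lem:f} we may also assume that $f\to f_\infty$ on $\C^+$. Then
\begin{equation}\label{inv}
f_\infty(\hat s_\infty(\zeta))=\zeta.
\end{equation}
By Theorem~\ref{thm:law} we may assume that $s$ converges in distribution to a random Nevanlinna function $s_\infty$, with $s_\infty-\hat s_\infty=\caO(1/\im\zeta)$. Its poles $x_i$ form a $\Sine$ process, so
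\[
\im s_\infty(x+\ii y)=cy+\sum_i\frac y{(x_i-x)^2+y^2}
\]
for some $c\ge0$. The number $c=\lim_{y\to\infty}\im\hat s_\infty(\ii y)/y$ is deterministic. Taking expectations gives $\im\hat s_\infty(x+\ii y)=cy+1+O(1/y)$, uniformly in $x$. The gradient estimate for harmonic functions then yields $\hat s_\infty'(\ii y)=c+O(y^{-2})$.

If $c=0$, then $\hat s_\infty(\ii y)$ converges to a point of $\C^+$ as $y\to\infty$. This contradicts \eqref{inv}.

If $c>0$, then $y\im\hat s_\infty(\ii y)\to\infty$ and $y|\hat s_\infty'(\ii y)|/\im\hat s_\infty(\ii y)\to1$. Let $y=y_N\to\infty$ slowly enough. Proposition~\ref{prop:flow}(ii) at $z=E+\ii\Delta y$ gives $\Var(y\im s(\ii y))\to0$. But for each fixed $y$, Theorem~\ref{thm:law} shows that this variance converges to the one in \eqref{sinevar}. It therefore stays bounded below if $y_N$ grows slowly enough, a contradiction.\qed

\section{Estimates along the Characteristics}\label{sec:flow}

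In this section we prove Proposition~\ref{prop:flow}. After multiplying $\Sigma$ and $z$ by $\im m(z)$, we may assume that $\im m=1$. Here we put $e_\alpha=\sigma_\alpha/(1+\sigma_\alpha m)$; these numbers again satisfy \eqref{circle}. For $0\le k\le M$ let
\[
\zeta_k=-\frac Nm+\sum_{\alpha\le k}e_\alpha,\qquad\ell_k=\im\zeta_k,\qquad A_k=\Big(\sum_{\alpha\le k}\sigma_\alpha\xi_\alpha\xi_\alpha^T-\zeta_k\Big)^{-1}.
\]
Then $A_0=m/N$ and, by \eqref{mp}, $A_M=G/N$. The heights $\ell_k=\ell_{k-1}-|e_k|^2$ decrease from $\ell_0=N/|m|^2$ to $\ell_M=\ell$, which we assume to be large. The time steps $h_k=|e_k|^2/\ell_{k-1}$ satisfy
\begin{equation}\label{steps}
h_k\le1/\ell_{k-1},\qquad\sum_kh_k\ell_{k-1}^{-c}\le\ell^{-c}/c\quad(c>0).
\end{equation}
We follow three quantities:
\[
V_k=\ell_k(\Tr A_k-m)+\frac1{2\ii},\qquad\Lambda_k=\ell_k\Tr A_k^2,\qquad Y_k=N\bv^TA_k\bv-m.
\]
Their initial values satisfy $V_0=1/(2\ii)$, $|\Lambda_0|=1$ and $Y_0=0$.

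\subsection{Adding one row}

Fix $k$, and write $A=A_{k-1}$, $L=\ell_{k-1}$, $e=e_k$, $h=h_k$ and $\xi=\xi_k$. Define the predictable quantities
\begin{equation}
\beta=\frac e{\bar e}\,\frac{\Tr A^2}{\Tr AA^*},\quad a_k=1-h(1-\beta),\quad\gamma_k=h(1-\re\beta),\quad\varrho_k=|e|^2\sum_a|A_{aa}|^2.
\end{equation}
Let $\delta=1-\re\beta$. We have $|\beta|\le1$ and $1-|\beta|^2+|1-\beta|^2=2\delta$. Hence
\begin{equation}\label{damp}
|a_k|^2\le1-\gamma_k.
\end{equation}
We write $\caO_k$ for $\caO$ conditioned on $\xi_1,\dots,\xi_{k-1}$. The symbol $\caN(x)$ denotes the sum of a martingale difference of size $\caO_k(\sqrt h\,x)$ and a term of size $\caO_k(hx)$.

\begin{lemma}\label{lem:step}
Suppose that $|V_{k-1}|\le L^{1/10}$. There are a martingale difference $\fm_k=\caO_k(\sqrt{\gamma_k})$ and an event $\mathcal G_k$, of conditional probability at least $1-C_qh^{q/2}$, such that on $\mathcal G_k$
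\begin{align}
V_k&=a_kV_{k-1}+\fm_k+O\big(\gamma_k+\sqrt{\gamma_k\varrho_k}\big)+\caN(L^{-2/5}),\label{recV}\\
\Lambda_k&=a_k\Lambda_{k-1}+\caN(L^{-2/5}),\label{recL}\\
Y_k&=Y_{k-1}+\caN\big((1+|Y_{k-1}|)L^{-1/2}\big).\label{recY}
\end{align}
\end{lemma}

The same $\gamma_k$ measures the noise in \eqref{recV} and the damping in \eqref{damp}.

\begin{proof}
Let $D=\Tr A-m=O(L^{-9/10})$. Then $\|A\|\le1/L$ and $\Tr AA^*=(1+\im D)/L$. Let $B=(A^{-1}-e)^{-1}$, so that $B-A=eAB$. Put $J=\Tr AB=O(1/L)$ and $Z_T=\xi^TT\xi-\Tr T$. The Sherman--Morrison formula gives
\begin{equation}\label{update}
A_k=B-\frac eR\,B\xi\xi^TB,\qquad R=1+e(Z_B+D+eJ).
\end{equation}
By \eqref{conc}, $Z_B=\caO_k(L^{-1/2})$. So the event $\mathcal G_k=\{|eZ_B|\le1/4\}$ has the stated probability. On it,
\begin{equation}\label{Rexp}
R^{-1}=1-eZ_B+\caO_k(|e|L^{-9/10}).
\end{equation}
Remainders involving $R^{-1}$ are defined to be zero off $\mathcal G_k$.

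\emph{Step 1: the increment of the trace.} Let $T=(eJ-B)B$. Take the trace of \eqref{update} and use $\Tr B^2-J=e\Tr AB^2$. This gives the exact identity
\[
\Tr A_k-\Tr A=\frac eR\big(Z_T+eJD+e\Tr AT\big).
\]
We have $\|T\|_\HS\lesssim L^{-3/2}$ and $e^2J=h\beta+O(hL^{-9/10})$. Since $\ell_k=(1-h)L$, \eqref{Rexp} yields
\begin{equation}\label{inc}
V_k-\frac1{2\ii}=a_kLD+LeZ_T-Le^2Z_BZ_T+Le^2\Tr AT+\caN(L^{-2/5}).
\end{equation}
The term $Le^2Z_BZ_T$ is $\caO_k(h)$, so its centered part is $\caN(L^{-1/2})$. The conditional mean of $Z_BZ_T$ is $2\Tr BT+\sum_a(\E\xi(a)^4-3)B_{aa}T_{aa}$.

\emph{Step 2: the size of $T$.} The matrix $U=1+2\ii LA=A(A^*)^{-1}$ is unitary. With the average $\langle S\rangle=\Tr SAA^*/\Tr AA^*$ we have $\beta=(1-2\ii e)\langle U\rangle$. Therefore
\[
2\ii L(e\Tr A^2-A)=\langle U\rangle-U+1-\beta+O(|D|).
\]
It follows that $\|T-T_1\|_\HS\lesssim L^{-12/5}$, where
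\[
T_1=\frac1{2\ii L}\big(\langle U\rangle-U+1-\beta\big)A.
\]
In \eqref{inc} we may thus replace $T$ by $T_1$ and $B$ by $A$, at the cost of $\caN(L^{-2/5})$. Since $\langle|U-\langle U\rangle|^2\rangle=1-|\beta|^2$,
\begin{equation}\label{fd}
\|T_1\|_\HS^2=\frac{\Tr AA^*}{4L^2}\big(1-|\beta|^2+|1-\beta|^2\big)\lesssim\frac\delta{L^3}.
\end{equation}
Hence $\fm_k:=LeZ_{T_1}=\caO_k(\sqrt{\gamma_k})$. By \eqref{fd} and the Cauchy--Schwarz inequality, the fourth-cumulant term contributes $O(\sqrt{\gamma_k\varrho_k})$. The rest of the drift is
\begin{align*}
-Le^2\Tr AT_1&=-\frac{h(1+\im D)}{2\ii}\Big(\beta(1-\beta)-\frac e{\bar e}\big\langle(U-\langle U\rangle)^2\big\rangle\Big)\\
&=-\frac{h(1-\beta)}{2\ii}+O(\gamma_k+h|D|).
\end{align*}
The main term equals $(a_k-1)/(2\ii)$. This explains the shift in the definition of $V_k$ and proves \eqref{recV}.

\emph{Step 3: the other recursions.} Square \eqref{update}, take the trace, and use $\Tr B^2=\Tr A^2+2e\Tr B^3+O(|e|^2L^{-3})$. We get
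\[
\Tr A_k^2-\Tr A^2=-2eZ_{B^3}+e^2(\Tr A^2)^2+\caO_k(|e|^2L^{-5/2}).
\]
Here $Z_{B^3}=\caO_k(L^{-5/2})$, $e^2\Tr A^2=h\beta(1+\im D)$ and $|\Lambda_{k-1}|\le2$. This gives \eqref{recL}. Finally, $N|B\bv|^2\lesssim(1+\im Y_{k-1})/L$ by the Ward identity. So \eqref{update} gives
\[
Y_k-Y_{k-1}=-Ne\big((\bv^TB\xi)^2-\bv^TB^2\bv\big)+\caO_k\big(|e|^2(1+|Y_{k-1}|)L^{-3/2}\big),
\]
which is \eqref{recY}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:flow}}

Let $\Pi_k=a_1\cdots a_k$. Let $\tau$ be the first $k$ at which $\mathcal G_k$ fails, or $|V_k|>\ell_k^{1/10}$, or $|\Lambda_k-\Pi_k\Lambda_0|>1/10$. Let $\mathcal A$ be the event that there is no such $k$. For $k>\tau$ we redefine $a_k=1-h_k$, and we set $\gamma_k$, $\varrho_k$ and all additive terms in \eqref{recV}--\eqref{recY} to zero. From now on $V$, $\Lambda$ and $Y$ denote the solutions of these recursions. They agree with the original quantities for $k<\tau$, and also at $k=\tau$ on $\mathcal G_\tau$.

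\emph{Bounds on $Y$, $\varrho$ and $\Lambda$.} Let $y_*=\max_k\|Y_k\|_{2q}$, which is finite. Burkholder's inequality, \eqref{recY} and \eqref{steps} give $y_*\le C(1+y_*)\ell^{-1/2}$. So $y_*\lesssim\ell^{-1/2}$ for $\ell\ge\ell_*$. Apply this to the coordinate vectors and use $|m|\ge1$ to obtain
\begin{equation}\label{rho}
\Big\|\sum_k\varrho_k\Big\|_q\lesssim\frac{|m|^2}N\sum_k|e_k|^2\le1.
\end{equation}
By Lemma~\ref{lem:mart} and \eqref{steps}, the terms $\caN(L^{-2/5})$ contribute $\caO(\ell^{-2/5})$ to the maximum of the solution of either remaining recursion. In particular,
\begin{equation}\label{Lam}
\max_k|\Lambda_k-\Pi_k\Lambda_0|=\caO(\ell^{-2/5}).
\end{equation}

\emph{Bound on $V$.} Call step $k$ \emph{early} if $|\Pi_{k-1}|>1/2$ and \emph{late} otherwise. Every step after a late step is late. By \eqref{damp}, the sum of $\gamma_k$ over the early steps is at most $3$. At a late step $k\le\tau$ we have $|\beta|=|\Lambda_{k-1}|/(1+\im D)\le3/4$. Thus $|a_k|\le1-h_k/4$ at all late steps.

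Split the term $O(\gamma_k+\sqrt{\gamma_k\varrho_k})$ into $O(\gamma_k)+O(\varrho_k)$. Let $V'$ solve \eqref{recV} with $V'_0=0$, driven only by the terms $\fm_k+O(\gamma_k)$ of the late steps. By Lemma~\ref{lem:mart} and \eqref{rho}, $\max_k|V_k-V'_k|$ is bounded in $L^q$. The process $V'$ vanishes before the first late step, and $\gamma_k\le2h_k$. Taylor's formula and Young's inequality therefore give
\[
\E|V'_k|^q\le(1-h_k/8)\,\E|V'_{k-1}|^q+C_qh_k.
\]
Hence $\|V_k\|_q\lesssim1$ for every $k$. On each block of indices with $2^j\ell\le\ell_k<2^{j+1}\ell$ we have $\sum h_k\le2$. By Lemma~\ref{lem:mart}, the maximum of $|V_k|$ over the block is also bounded in $L^q$. Consequently
\[
\p(\mathcal A^c)\lesssim\sum_kh_k^{q/2}+\sum_{j\ge0}(2^j\ell)^{-q/10}+\ell^{-2q/5}\lesssim\ell^{-q/10}.
\]
On $\mathcal A$ we have $V_M=\ell(m_Q-m)+1/(2\ii)$ and $Y_M=\bv^TG\bv-m$. This proves (i), and with it Theorem~\ref{thm:law}.

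\emph{Proof of} (ii). All limits below are in probability. On $\mathcal A$ we have $\Lambda_M=\eta m_Q'$, and $\eta(m_Q'-m')=\caO(1/\ell)$ by Theorem~\ref{thm:law}. By \eqref{Lam}, $\Pi_M-\eta m'/\Lambda_0\to0$. So $|\Pi_M|\to1$, and $\sum\gamma_k\to0$ by \eqref{damp}. By \eqref{rho}, also $\sum\sqrt{\gamma_k\varrho_k}\to0$. Apply Lemma~\ref{lem:mart} to the terms $\fm_k$, switched off once $\sum_{j\le k}\gamma_j$ exceeds an arbitrarily small constant. This shows that $V_M-\Pi_MV_0\to0$. Thus $N\eta(m_Q-m)$ differs from a bounded deterministic sequence by a term tending to zero. Its moments are bounded by Theorem~\ref{thm:law}, so its variance tends to zero.\qed

\section{Fluctuation averaging lemma}\label{sec:fa}

In this section we prove Proposition~\ref{prop:fa}. Let $\zeta_0=y(\pm1+\ii)$ with $1\le y\le\fn^{1/5}$. Functions are evaluated at $\zeta_0$. Put
\[
\mathcal D\varphi=\tfrac12\big(y\im\varphi-y^2\re\varphi'\big),
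\]
so that $P^2=\mathcal D\sG$. Expanding \eqref{K} gives $\caK=\sum_{\alpha,\beta}b_\alpha\bar b_\beta k_{\alpha\beta}$, where
\begin{equation}\label{kab}
k_{\alpha\beta}=y^2(\im\psi)^2-\mathcal D(u+v-s)+(u-s)\overline{(v-s)}+y^2(u-s)'\,\overline{(v-s)'}
\end{equation}
with $u=s_\alpha$, $v=s_\beta$ and $\psi=\chi_\alpha^T\sG\chi_\beta$. By Lemma~\ref{lem:neg},
\begin{equation}\label{diag}
\E|k_{\alpha\alpha}|\lesssim y^2.
\end{equation}

\subsection{Population eigenvalues as angles}

Fix $\alpha\ne\beta$ and $\mathbb T=\{\alpha,\beta\}$. For a real diagonal matrix $\phi=\operatorname{diag}(\phi_1,\phi_2)$ define
\begin{equation}\label{rot}
\begin{gathered}
R=\cos\phi+\sin\phi\,S^\circ,\qquad s=s^\circ-(\log\det R)',\\
S=\begin{pmatrix}u&\psi\\\psi&v\end{pmatrix}=(\cos\phi\,S^\circ-\sin\phi)R^{-1}.
\end{gathered}
\end{equation}
Let $k(\phi_1,\phi_2)$ be the right side of \eqref{kab} with these values. When both sines are nonzero,
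\[
S=\cot\phi-(\sin\phi)^{-1}(\cot\phi+S^\circ)^{-1}(\sin\phi)^{-1}.
\]
By the Woodbury formula, $u,v,\psi,s$ therefore take their previous values at $\phi=\operatorname{diag}(\theta_\alpha,\theta_\beta)$.

Setting $\phi_1=0$ corresponds to letting $t_\alpha\to0$. This removes row $\alpha$ from $\sG$ and replaces $\chi_\alpha$ by $\xi_\alpha$. Then $k$ is linear in $\xi_\alpha\xi_\alpha^T-1$, with coefficients independent of $\xi_\alpha$. The same holds for row $\beta$, so
\[
\E k(0,\theta_\beta)=\E k(\theta_\alpha,0)=\E k(0,0)=0.
\]
These three variables and $k_{\alpha\beta}$ are $\caO(N^C)$, by \eqref{sm2}, \eqref{ward} and Assumption~\ref{ass}. With the event $\Omega$ of Lemma~\ref{lem:neg} we obtain, for every $D$,
\begin{equation}\label{mixed}
\E k_{\alpha\beta}=\int_0^{\theta_\alpha}\!\!\int_0^{\theta_\beta}\E[\mathbf 1_\Omega\,\partial_1\partial_2k]\,\dd\phi_2\,\dd\phi_1+O(N^{-D}).
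\end{equation}
To justify this, note that $\im\big(R^*(\cos\phi\,S^\circ-\sin\phi)\big)=\im S^\circ$. Hence, for all $\phi$,
\begin{equation}\label{Rinv}
\|R^{-1}\|\le(1+\|S^\circ\|)\,\|(\im S^\circ)^{-1}\|,
\end{equation}
and the right side is $\caO(1)$ on $\Omega$.

\begin{lemma}\label{lem:mixed}
Uniformly in $\phi$,
\[
\E[\mathbf 1_\Omega\,\partial_1\partial_2k]=2y^2\re\big(\ee^{-2\ii(\phi_1+\phi_2)}\,\E(s^\circ)'(\zeta_0)\big)+O(y^{-1/2}).
\]
\end{lemma}
\begin{proof}
Differentiating \eqref{rot} gives
\[
\partial_1u=-(1+u^2),\qquad\partial_1\psi=-u\psi,\qquad\partial_1v=-\psi^2,\qquad\partial_1s=-u'.
\]
The formulas for $\partial_2$ follow by exchanging $u$ and $v$. Let $Y=S^\circ-\ii=\caO(y^{-1/2})$. Then
\begin{equation}\label{SY}
S-\ii=\ee^{-\ii\phi}YR^{-1},\qquad R=\ee^{\ii\phi}+\sin\phi\,Y.
\end{equation}
On $\Omega$ it follows that $S-\ii=\caO(y^{-1/2})$ and $s-\ii=\caO(y^{-1})$. Each derivative in $\zeta$ gains a factor $1/y$. In particular $u-s$, $v-s$ and their derivatives in $\phi$ are $\caO(y^{-1/2})$. So the last two terms of \eqref{kab} contribute $O(1/y)$. For the first two terms we compute
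\begin{align}
\partial_1\partial_2(\im\psi)^2&=|\psi|^2\re\psi^2+2|\psi|^2\re u\re v-\re(\psi^4+2uv\psi^2),\label{d1}\\
\partial_1\partial_2(u+v-s)&=2(u+v)\psi^2-(\psi^2)'.\label{d2}
\end{align}
By \eqref{Rinv} and \eqref{SY}, on $\Omega$ we may expand \eqref{d1} in $Y$ and $\bar Y$ up to degree four, with remainder $\caO(y^{-5/2})$. In the resulting polynomial, dropping $\mathbf 1_\Omega$ costs $O(N^{-D})$.

Next we replace the $2N$ entries of $\xi_\alpha$ and $\xi_\beta$ by Gaussians, one at a time. By \eqref{apriori}, the third derivative of the polynomial in one entry is $\caO(N^{-1}g^{-1/2})$. The expectation therefore changes by $O(g^{-1/2})=O(y^{-5/2})$.

For Gaussian rows, condition on $\sG^\circ$. The mean of $Y$ is $s^\circ-\ii=\caO(1/y)$. A joint cumulant of order $r\ge2$ of entries of $Y$ and $\bar Y$ is a constant times $\Tr(\sG^\circ)^j(\overline{\sG^\circ})^{r-j}=\caO(y^{1-r})$. If no conjugate occurs, the trace is a multiple of the $(r-1)$-th derivative of $s^\circ$, and so it is $\caO(y^{-r})$. Finally, the three entries $Y_{11},Y_{22},Y_{12}$ are uncorrelated with each other and with each other's conjugates.

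Consequently a holomorphic monomial of degree $r$ in $Y$ has expectation $O(y^{-r})$. The first two terms of \eqref{d1} are quartic to leading order. The pairings of the first contain $\E Y_{12}^2$, and those of the second vanish, so these quartic terms have expectation $O(y^{-3})$. Only the quadratic part $-\ee^{-2\ii(\phi_1+\phi_2)}Y_{12}^2$ of $uv\psi^2$ remains, and $\E Y_{12}^2=\E(s^\circ)'$. After multiplication by $y^2$, this is the stated main term.

The right side of \eqref{d2} is $4\ii\,\ee^{-2\ii(\phi_1+\phi_2)}Y_{12}^2+\caO(y^{-3/2})$ on $\Omega$. Its expectation on $\Omega$ is $O(y^{-3/2})$, uniformly within distance $y/2$ of $\zeta_0$. Applying $\mathcal D$ gives $O(y^{-1/2})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fa}}

The local law only shows that the main term in Lemma~\ref{lem:mixed} is bounded. We remove it by averaging over $\zeta_0$. Let $\zeta_\pm=y(\pm1+\ii)$, $y_1=\fn^{1/5}$ and $\varphi=\E(s^\circ)'$. Since $\zeta_\pm^2=\pm2\ii y^2$,
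\[
\int_1^{y_1}y^2\big(\varphi(\zeta_+)+\varphi(\zeta_-)\big)\frac{\dd y}y=\frac1{2\ii}\Big(\int_{1+\ii}^{y_1(1+\ii)}-\int_{-1+\ii}^{y_1(-1+\ii)}\Big)\zeta\varphi(\zeta)\,\dd\zeta.
\]
By Cauchy's theorem, the right side reduces to integrals over the two horizontal segments joining the rays. Between the rays $|\varphi(\zeta)|\lesssim|\zeta|^{-2}$, by \eqref{apriori}. So both integrals are $O(1)$.

Now combine \eqref{mixed} with Lemma~\ref{lem:mixed} and $|\theta_\alpha|\lesssim|e_\alpha|$. For $\alpha\ne\beta$ this gives
\[
\Big|\int_1^{y_1}\E\big[k_{\alpha\beta}(\zeta_+)+k_{\alpha\beta}(\zeta_-)\big]\frac{\dd y}y\Big|\lesssim|e_\alpha||e_\beta|+N^{-D}.
\]
Together with \eqref{diag} and $M\le N^{1/\fc}$, we obtain for large $D$
\[
\int_1^{y_1}\E\big[\caK(\zeta_+)+\caK(\zeta_-)\big]\frac{\dd y}y\lesssim\Big(\sum|b_\alpha||e_\alpha|\Big)^2+(y_1^2+MN^{-D})\sum|b_\alpha|^2\lesssim1.
\]
The integrand is nonnegative, and $\int_1^{y_1}\dd y/y=\frac15\log\fn$. Some $\zeta_0$ on the two rays therefore satisfies $\E\caK(\zeta_0)\lesssim1/\log\fn$.\qed

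\appendix
\section{The conductance of Jacobi and power-law populations}\label{app}

Put $\omega(z)=-1/m(z)$ and
\[
F(\omega)=\omega+\frac1N\sum_\alpha\frac{\sigma_\alpha\omega}{\omega-\sigma_\alpha}.
\]
Then $\omega(z)$ is the only solution of $F(\omega)=z$ in $\C^+$. With $\omega_*=\omega(z_*)$ we have $g=N(\im\omega_*/|\omega_*|)^2$ and $\fn=g|F'(\omega_*)|$.

\begin{lemma}\label{lem:test}
Let $\omega_1\in\C^+$ and $\eta_1=\im\omega_1$, and suppose that $\vartheta:=\eta_1/|\omega_1|\to0$.

\emph{(a)} Suppose that $N\vartheta^2\to\infty$, that $F(\omega_1)=E+o(\eta_1)$, and that $F'\to c>0$ uniformly on $|\omega-\omega_1|\le\eta_1/4$. Then $\fn=(c+o(1))N\vartheta^2$.

\emph{(b)} Suppose that $N\vartheta^2\asymp1$, $|F(\omega_1)-E|\lesssim\eta_1$ and $\im F(\omega_1)\gtrsim\eta_1$. Then $\fn\lesssim1$.
\end{lemma}
\begin{proof}
In case (a), Rouch\'e's theorem gives $\omega(z)=\omega_1+o(\eta_1)$ whenever $z=E+o(\eta_1)$. It follows that $\Delta=(1+o(1))\eta_1/(N\vartheta^2)$, which proves the claim.

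In case (b), for $\omega=\omega(z)$ we have
\[
z-F(\omega_1)=(\omega-\omega_1)\Big(1-\frac1N\sum_\alpha\frac{\sigma_\alpha^2}{(\omega-\sigma_\alpha)(\omega_1-\sigma_\alpha)}\Big).
\]
By \eqref{ward} and the Cauchy--Schwarz inequality, the normalized sum has modulus at most $(1-\im F(\omega_1)/\eta_1)^{1/2}$, as in the proof of \cite[Lemma 4.1]{KLP}. Thus $|\omega(z)-\omega_1|\lesssim|z-E|+\eta_1$. Since $\im\omega(z)\ge\im z$, we get $\Delta\lesssim\eta_1$. Hence $|\omega_*-\omega_1|\lesssim\eta_1$ and $\fn\le2g\lesssim1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex}]
(i) By the global Marchenko--Pastur law, Assumption~\ref{ass} holds with probability tending to one. Let $F_\nu=\E F$, and let $\omega_\nu(z)\in\C^+$ solve $F_\nu(\omega)=z$. For small $\kappa$ and $\eta$, it is shown in \cite[Theorem 2.7, Lemma A.5 and the proof of Lemma 4.1]{KLP} that
\[
|\omega_\nu(E+\ii\eta)-1|\lesssim\kappa+\eta,\qquad\im\omega_\nu(E+\ii\eta)\asymp\kappa^b+\eta.
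\]
Let $\omega_1=\omega_\nu(E+\ii KN^{-1/2})$ with $K\ge1$ fixed. The analogue of \eqref{ward} for $\nu$ gives $\Var F(\omega)\lesssim1/N$ for $|\omega-\omega_1|\le\eta_1/2$.

If $N\kappa^{2b}$ is bounded, Lemma~\ref{lem:test}(b) applies with probability $1-O(K^{-2})$. So $\fn$ is tight.

If $N\kappa^{2b}\to\infty$, then $\eta_1\asymp\kappa^b\gg N^{-1/2}$. By Cauchy's formula, $F'-F_\nu'\to0$ in probability, uniformly on $|\omega-\omega_1|\le\eta_1/4$. On this disc
\[
F_\nu'(\omega)=1-\frac1d\int\frac{t^2\,\nu(\dd t)}{(\omega-t)^2}\to1-\frac{d_+}d>0.
\]
Indeed, after one integration by parts, the region $1-t\le2|1-\omega|$ contributes $O(\kappa^{b-1}|\log\kappa|)$, and dominated convergence applies to the rest. Lemma~\ref{lem:test}(a) gives $\fn\asymp N\kappa^{2b}$ with probability tending to one. Both directions now follow from Theorem~\ref{thm:main}, applied to sequences of realizations of $\Sigma$.

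(ii) The part of $Q$ coming from the rows $\alpha>k$ has expected trace $O(k\sigma_k)$. So $Q$ has on average $O(k)$ eigenvalues above $E$, and Assumption~\ref{ass} follows from \eqref{count}. Let $\omega=\sigma_k(1+v)$ with $v\in\C^+$ small. The function $x\mapsto((1+v)x^a-1)^{-1}$ has total variation $O(1/\im v)$. Comparing the sum in $F$ with an integral gives
\[
\frac{F(\omega)}{\sigma_k}=(1+v)\Big(1+\frac kNT(v)\Big)+O\Big(\frac1{N\im v}\Big),\qquad T(v)=\int_0^{M/k}\frac{\dd x}{(1+v)x^a-1}.
\]
Deforming the contour near $x=1$ shows that $T$ extends holomorphically to a fixed neighborhood of $0$, with uniform bounds, and that $\im T(0)=-\pi/a$.

If $k/\sqrt N\to\infty$, apply Lemma~\ref{lem:test}(a) with $v=-kT(0)/N$ and $c=1$. It gives $\fn=(1+o(1))\pi^2k^2/(a^2N)$. If $k\lesssim\sqrt N$, apply Lemma~\ref{lem:test}(b) with $v=\ii KN^{-1/2}$ and $K$ large. Theorem~\ref{thm:main} completes the proof.
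\end{proof}

\end{document}
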